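\documentclass[11pt,leqno]{article}
\usepackage[T1]{fontenc}
\usepackage{lmodern}
\usepackage[a4paper,margin=2.8cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}
\allowdisplaybreaks
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{assumption}[theorem]{Assumption}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\Q}{\mathbb Q}
\newcommand{\E}{\mathbb E}
\newcommand{\F}{\mathcal F}
\newcommand{\cG}{\mathcal G}
\newcommand{\cE}{\mathcal E}
\newcommand{\cD}{\mathcal D}
\newcommand{\cT}{\mathcal T}
\newcommand{\cI}{\mathcal I}
\newcommand{\dd}{\,\mathrm d}
\newcommand{\one}{\mathbf 1}
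\newcommand{\Id}{\mathrm{Id}}
\newcommand{\eps}{\varepsilon}
\newcommand{\br}[1]{\langle #1\rangle}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator*{\osc}{osc}
\DeclareMathOperator*{\esssup}{ess\,sup}

\title{Backward stochastic partial differential equations with measurable random coefficients:\\ the Krylov--Safonov estimate holds and the Evans--Krylov estimate fails}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study super-parabolic backward stochastic partial differential equations in nondivergence form. All coefficients are random and merely measurable, including the one multiplying the gradient of the martingale integrand. We prove an interior H\"older estimate whose constants depend only on the space dimension, the ellipticity and the size of the coefficients. It follows that the value function of Peng's stochastic Hamilton--Jacobi--Bellman equation, with Lipschitz data and controlled nondegenerate diffusion, is $C^{1,\alpha}$ in space. Classical regularity is false. For $d\ge5$ and $\alpha>2/(d-2)$, we construct a uniformly parabolic Bellman equation, with smooth terminal data and coefficients depending only on time and the control, whose solution is not $C^{1,\alpha}$. The proofs combine optimal transport with a capacity constraint, occupation estimates for conditional laws, and an anisotropic renormalization.
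\end{abstract}

\section{Introduction}

In nonlinear filtering, the conditional law of a hidden diffusion is dual to the solution of a backward stochastic partial differential equation (BSPDE). In stochastic control with random coefficients, the value function is governed by a nonlinear equation of the same kind. A basic question in both subjects is how much spatial regularity the noise produces when the coefficients supply little or none.

Under a reference probability $\Q$, consider the signal
\begin{equation}\label{eq:X}
\dd X_t=b\dd t+\sigma\dd W_t+\rho\dd Y_t .
\end{equation}
Here $W$ and $Y$ are independent Brownian motions, $Y$ is observed, and the coefficients may depend on the state and on the whole past of $Y$. With $a=\sigma\sigma^\top+\rho\rho^\top$, the associated linear BSPDE is
\begin{equation}\label{eq:BSPDE}
\dd f_t=-\Bigl(\tfrac12a^{ij}D_{ij}f_t+\rho^{ik}D_ig_t^k+b\cdot Df_t+h\cdot g_t+\ell\Bigr)\dd t+g_t\cdot\mathrm dY_t .
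\end{equation}
When the coefficients also depend on a control $v$, dynamic programming leads to the stochastic Hamilton--Jacobi--Bellman (HJB) equation of Peng \cite{Peng},
\begin{equation}\label{eq:HJB}
\dd f_t=-\sup_{v}\Bigl(\tfrac12a^{ij}D_{ij}f_t+\rho^{ik}D_ig_t^k+b\cdot Df_t+\ell\Bigr)\dd t+g_t\cdot\mathrm dY_t,\qquad f_T=\gamma .
\end{equation}
The deterministic theory of such equations rests on the Aleksandrov--Krylov estimate \cite{Kr80}, the Krylov--Safonov H\"older estimate \cite{KS}, and the Evans--Krylov $C^{2,\alpha}$ estimate \cite{Evans,Kr82}. We show that the first two extend to BSPDEs with predictable coefficients and that the third does not.

One line of work on \eqref{eq:BSPDE} transfers regularity from the coefficients to the solution. It includes the degenerate theory of Ma and Yong \cite{MY} and Du, Tang and Zhang \cite{DTZ}, the latter used for the filtering equations by Crisan and Pardoux \cite{CP}. The starting point of the present paper is the work of Xiong, Xu, Xu and Yang \cite{XXXY}. They treat $\rho=0$ with unbounded coefficients having more than $d/2+3$ bounded derivatives.

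A second line uses nondegeneracy. The $L^p$ theory of Du, Qiu and Tang \cite{DQT} and the Schauder theories of Tang and Wei \cite{TW} and Li, Tang and Ye \cite{LTY} require leading coefficients that are continuous in space. The application to \eqref{eq:HJB} in \cite{LTY} is to uncontrolled diffusion. For measurable coefficients in divergence form, Qiu and Tang \cite{QT} prove maximum principles. For controlled diffusion, Qiu \cite{Qiu18,Qiu26} develops a theory of viscosity solutions, and the value function inherits Lipschitz continuity from the data. We know of no earlier H\"older estimate for \eqref{eq:BSPDE} with measurable $a$ and $\rho$. The obstacle is the term $\rho^{ik}D_ig^k$. If $\rho=0$, one can condition \eqref{eq:X} on the path of $Y$, and a smooth $\rho$ can be removed by a stochastic flow. For measurable $\rho$ neither device is available.

Our main tool is the least cost of transporting a Gaussian measure onto a measure dominated by $\kappa\mu_t$, where $\mu_t$ is the conditional law of $X_t$. The observed noise raises this cost at a mean rate that is bounded independently of $\kappa$. The unobserved noise lowers it quickly if the transported measure is concentrated. Comparing many values of $\kappa$ shows that the density of $\mu_t$ is rarely small. Avoiding covering arguments by comparing different levels is an idea from Mooney's proof \cite{Mooney} of the elliptic Krylov--Safonov theorem, which uses contact sets of paraboloids. The constrained transport problem is studied in \cite{CM,Fig,DMSV}.

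The paper makes the following contributions.
\begin{enumerate}
\item We bound from above and from below the time that an It\^o process spends in an observation-dependent random set. In particular, the filter has a positive density for bounded measurable coefficients and correlated noise.
\item We prove the Krylov--Safonov estimate for \eqref{eq:BSPDE}. It is local, so the growth of the coefficients at infinity plays no role. Its constants do not depend on the dimension of the noise.
\item We prove that the value function of \eqref{eq:HJB} is $C^{1,\alpha}$ under the usual Lipschitz assumptions and nondegeneracy. Both diffusion coefficients may be controlled.
\item We show that the Evans--Krylov theorem fails for Bellman equations that are only measurable in time, even deterministic ones. By contrast, linear Schauder estimates need no time regularity \cite{Brandt}. The singular solutions of \cite{NTV,Sil} concern nonconvex equations.
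\end{enumerate}

Section~\ref{sec:main} states the results. Section~\ref{sec:occ} proves the occupation estimates, and Section~\ref{sec:holder} derives the regularity theorems. Section~\ref{sec:example} constructs the singular solution. Section~\ref{sec:end} contains concluding remarks.

\section{Assumptions and statement of the main theorems}\label{sec:main}

Let $(\Omega,\F,\mathbb F,\Q)$ satisfy the usual conditions, and let $(W,Y)$ be a finite-dimensional standard $\mathbb F$-Brownian motion. Matrices carry the Hilbert--Schmidt norm. We write $\br x=(1+|x|^2)^{1/2}$ and $B_r=B_r(0)$. The letter $\varphi$ denotes both the standard Gaussian measure on $\R^d$ and its density. A field or set in $(\omega,t,x)$ is \emph{predictable} if it is measurable for the product of the predictable and Borel sigma-fields. Fix $\lambda>0$ and $K\ge1$.

\begin{definition}
A process $X$ is \emph{admissible} if it satisfies \eqref{eq:X} with $\mathbb F$-predictable processes $b,\sigma,\rho$ such that
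\begin{equation}\label{eq:ell}
|b|,\ |\sigma|,\ |\rho|\le K,\qquad \sigma\sigma^\top\ge\lambda\,\Id .
\end{equation}
\end{definition}

Let $\mathbb G$ be the filtration $\cG_t=\F_0\vee\sigma(Y_s:s\le t)$. Let $\mathbf m=\Q\otimes\mathrm dt\otimes\varphi$, a probability measure on $\Omega\times(0,1]\times\R^d$.

\begin{theorem}[Occupation estimates]\label{thm:occ}
Let $X$ be admissible on $[0,1]$, with $|X_0|\le K$.
\begin{enumerate}
\item[(i)] There is $C=C(d,\lambda,K)$ such that every $\mathbb G$-predictable field $\psi\ge0$ satisfies
\[
\E\int_0^1\psi_t(X_t)\dd t\le C\Bigl(\E\int_0^1\!\!\int_{\R^d}\psi^{d+1}\dd x\dd t\Bigr)^{1/(d+1)} .
\]
\item[(ii)] For each $\delta>0$ there is $c_\delta=c(\delta,d,\lambda,K)>0$ such that every $\mathbb G$-predictable set $\Gamma$ with $\mathbf m(\Gamma)\ge\delta$ satisfies $\E\int_0^1\one_\Gamma(t,X_t)\dd t\ge c_\delta$.
\end{enumerate}
\end{theorem}

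\begin{corollary}\label{cor:filter}
Let $X$ be as above and let $\mathbb P$ be equivalent to $\Q$. For almost every $(\omega,t)$, the $\mathbb P$-conditional law of $X_t$ given $\cG_t$ is equivalent to Lebesgue measure.
\end{corollary}

For Lipschitz coefficients, the existence and regularity of the filtering density are studied in \cite{Kr09}.

In the remaining statements $T>0$ is fixed, $\mathbb F$ is the augmented natural filtration of $(W,Y)$, and $\mathbb F^Y$ is that of $Y$.

\begin{assumption}\label{ass:lin}
The coefficients $b,\sigma,\rho,h,\ell$ are $\mathbb F^Y$-predictable fields on $[0,T]\times B_2$. They satisfy \eqref{eq:ell}, $|h|\le K$, and $\|\ell\|_*:=\esssup_\omega\|\ell\|_{L^{d+1}((0,T)\times B_2)}<\infty$.
\end{assumption}

For a ball $B$, define the following sum of spaces of $\mathbb F^Y$-predictable fields:
\[
\mathbb X(B)=L^{d+1}\bigl(\Omega\times(0,T)\times B\bigr)+L^1\bigl(\Omega\times(0,T);L^\infty(B)\bigr).
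\]

\begin{definition}\label{def:sol}
A \emph{strong solution} of \eqref{eq:BSPDE} on $[0,T]\times B_2$ is a pair of $\mathbb F^Y$-predictable fields $(f,g)$ with the following properties. The field $f$ is bounded and continuous in $(t,x)$, and $g$ is square integrable. The fields $Df,D^2f,g,Dg$ belong to $\mathbb X(B_2)$. Equation \eqref{eq:BSPDE} holds when tested against any function in $C_c^\infty(B_2)$.
\end{definition}

The first summand of $\mathbb X$ accommodates $W^{2,d+1}$ solutions. The second accommodates smooth solutions with the integrability obtained in \cite{XXXY}.

\begin{theorem}[H\"older estimate]\label{thm:holder}
There are $\alpha\in(0,1)$ and $C$, depending only on $d,\lambda,K$, with the following property. Under Assumption~\ref{ass:lin}, every strong solution of \eqref{eq:BSPDE} satisfies, almost surely,
\[
|f_t(x)-f_t(x')|\le C\bigl(\|f\|_\infty+\|\ell\|_*\bigr)\Bigl(\frac{|x-x'|}{\sqrt{1\wedge(T-t)}}\Bigr)^{\alpha},\qquad t<T,\quad x,x'\in B_{1/2}.
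\]
\end{theorem}

We turn to the control problem.

\begin{assumption}\label{ass:control}
The control set $U$ is a compact subset of a Euclidean space. The coefficients $(b,\sigma,\rho,\ell)_t(x,v)$ are $\mathbb F^Y$-predictable, uniformly continuous in $(x,v)$ for each $(\omega,t)$, and satisfy \eqref{eq:ell}. The terminal field $\gamma$ is $\F^Y_T\otimes\mathcal B(\R^d)$-measurable. All five functions are bounded by $K$ and $K$-Lipschitz in $x$.
\end{assumption}

For an $\mathbb F$-predictable $U$-valued control $u$, let $X^{t,x,u}$ solve \eqref{eq:X} from $(t,x)$. The value function associated with \eqref{eq:HJB} is
\[
V_t(x)=\esssup_uJ(t,x;u),\quad
J(t,x;u)=\E\Bigl[\gamma(X_T^{t,x,u})+\int_t^T\!\ell_s(X_s^{t,x,u},u_s)\dd s\Bigm|\F_t\Bigr].
\]
We use its continuous version.

\begin{theorem}[Gradient estimate]\label{thm:grad}
Under Assumption~\ref{ass:control}, there are $\alpha=\alpha(d,\lambda,K)\in(0,1)$ and $C=C(d,\lambda,K,T)$ such that, almost surely, for all $t<T$ the function $V_t$ is continuously differentiable and
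\[
|DV_t(x)-DV_t(x')|\le C(T-t)^{-\alpha/2}|x-x'|^\alpha,\qquad x,x'\in\R^d .
\]
\end{theorem}

\begin{theorem}[A singular Bellman equation]\label{thm:example}
Let $d\ge5$ and $2/(d-2)<\alpha<1$. For suitable $\lambda,K,T$ there are data satisfying Assumption~\ref{ass:control} such that:
\begin{enumerate}
\item[(i)] $b,\rho,\ell$ vanish, $\sigma_t(v)$ is deterministic and independent of $x$, and $\gamma\in C_c^\infty(\R^d)$ is deterministic;
\item[(ii)] $V_0$ is not of class $C^{1,\alpha}$ in any neighbourhood of the origin.
\end{enumerate}
\end{theorem}

\begin{remark}
After time reversal, Theorem~\ref{thm:example} exhibits finite-time blow-up of second derivatives for an equation $\partial_tu=F(t,D^2u)$, with $F(t,\cdot)$ convex, positively homogeneous and uniformly elliptic. Thus \eqref{eq:HJB} need not have a solution that is $C^2$ in space at every time, however smooth the data are in $x$. Letting $d\to\infty$ shows that no exponent in Theorem~\ref{thm:grad} is valid for all $d,\lambda,K$.
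\end{remark}

\section{Occupation estimates}\label{sec:occ}

We first establish two deterministic properties of a transport functional. We then evaluate the functional along the conditional laws of a split version of \eqref{eq:X}.

\subsection{Transport with a capacity constraint}

Let $\mu$ be a probability measure on $\R^d$ with finite second moment, and let $\kappa\ge1$. Define
\begin{equation}\label{eq:E}
\cE_\kappa(\mu)=\min\Bigl\{\frac12\int|x-y|^2\,\pi(\mathrm dx,\mathrm dy):\ \pi_1\le\kappa\mu,\ \pi_2=\varphi\Bigr\},
\end{equation}
where $\pi$ is a probability measure with marginals $\pi_1,\pi_2$. The competitors form a nonempty, convex, weakly compact set, so the minimum is attained. Each minimizer is an optimal coupling of its marginals. By Brenier's theorem it is therefore carried by the graph of a map $y\mapsto x$. Applying this to the average of two minimizers shows that the minimizer is unique. By measurable selection, it depends measurably on $\mu$.

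Let $\nu$ be its first marginal. We identify absolutely continuous measures with their densities. If $\mu$ has a density, so does $\nu$, and we set
\[
\cD_\kappa(\mu)=\int_{\R^d}\nu^{1+1/d}\dd x .
\]
Note that $\nu=\mu$ when $\kappa=1$.

\begin{lemma}[Level sets]\label{lem:level}
If $\mu$ has density $p$, then for every $L>1$,
\[
\tfrac12\,\varphi\bigl(\{\kappa p\le\varphi/2\}\bigr)\le L\,\varphi\bigl(\{\varphi<\kappa p\le L\varphi\}\bigr)+\frac{C_d}{\log L}\bigl(1+\cE_\kappa(\mu)+\cD_\kappa(\mu)\bigr).
\]
\end{lemma}

\begin{proof}
We first prove the saturation property
\begin{equation}\label{eq:sat}
\nu=\kappa p\quad\text{a.e. on }\{\nu>\varphi\},
\end{equation}
which is familiar from \cite{CM,Fig,DMSV}. Let $\pi$ be the minimizer, let $A=\{\nu<\kappa p\}$, and let $(x_0,y_0)\in\operatorname{supp}\pi$ with $r=|x_0-y_0|>0$. We claim that $A\cap B_r(y_0)$ is null.

Otherwise, for some $\eps>0$, the measure $(\kappa p-\nu)\one_{B_{r-4\eps}(y_0)}$ is nonzero. Let $\bar\nu$ be its normalization, and let $\pi'$ be the restriction of $\pi$ to $B_\eps(x_0)\times B_\eps(y_0)$. For small $s>0$, the measure $\pi-s\pi'+s\,\bar\nu\otimes\pi'_2$ is a competitor. It replaces distances of at least $r-2\eps$ by distances of at most $r-3\eps$, which contradicts minimality.

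Hence $x_0$ is not a density point of $A$. Since $\nu$ is absolutely continuous, $\pi$-almost every pair $(x,y)$ with $x\in A$ satisfies $x=y$. Thus $\nu\le\varphi$ a.e.\ on $A$, which is \eqref{eq:sat}.

Both $\nu$ and $\varphi$ have mass one, so \eqref{eq:sat} gives
\[
\int(\varphi-\kappa p)^+\le\int(\varphi-\nu)^+=\int(\nu-\varphi)^+
\le L\,\varphi\bigl(\{\varphi<\kappa p\le L\varphi\}\bigr)+\nu\bigl(\{\nu>L\varphi\}\bigr).
\]
The first integral is at least $\frac12\varphi(\{\kappa p\le\varphi/2\})$. The last term is at most $(\log L)^{-1}\int\nu\log^+(\nu/\varphi)$. To finish, use
\[
\log^+(\nu/\varphi)\le d\,\nu^{1/d}+\tfrac12|x|^2+C_d,\qquad \int|x|^2\nu\le4\cE_\kappa(\mu)+2d .\qedhere
\]
\end{proof}

Let $P_s$ denote convolution with the centred Gaussian law of covariance $s\,\Id$.

\begin{lemma}[Dissipation]\label{lem:heat}
For every $s>0$,
\[
\cE_\kappa(P_s\mu)+\frac d2\int_0^s\cD_\kappa(P_r\mu)\dd r\le\cE_\kappa(\mu)+\frac d2\,s .
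\]
\end{lemma}

\begin{proof}
Let $\nu$ be any probability measure with finite second moment, and put $\nu_\tau=P_\tau\nu$. For $\tau>0$ this is a smooth positive density with $\int|D\nu_\tau|^2/\nu_\tau\le d/\tau$. It solves the continuity equation with velocity $-\frac12D\log\nu_\tau$. So the curve is absolutely continuous for the quadratic Wasserstein distance $\mathcal W$, up to $\tau=0$.

Let $D\Phi$ be the Brenier map from $\nu_\tau$ to $\varphi$, where $\Phi$ is a finite convex function. The formula for the derivative of $\mathcal W^2$ along such a curve \cite[Theorem~8.4.7]{AGS} gives, for a.e.\ $\tau$,
\[
\frac{\mathrm d}{\mathrm d\tau}\,\frac12\mathcal W^2(\nu_\tau,\varphi)=\frac12\int(D\Phi-x)\cdot D\nu_\tau\le\frac d2-\frac12\int\nu_\tau\tr\nabla^2\Phi .
\]
Here $\nabla^2\Phi$ is the absolutely continuous part of the Hessian, and we dropped the nonnegative singular part. The integration by parts is justified by a cutoff, since $D\Phi$ and $D\log\nu_\tau$ belong to $L^2(\nu_\tau)$.

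By the Jacobian equation \cite[Theorem~4.4]{McCann}, $\det\nabla^2\Phi=\nu_\tau/\varphi(D\Phi)\ge\nu_\tau$ a.e. The arithmetic--geometric mean inequality gives $\tr\nabla^2\Phi\ge d\,\nu_\tau^{1/d}$. Therefore
\begin{equation}\label{eq:W}
\tfrac12\mathcal W^2(\nu_\tau,\varphi)\le\tfrac12\mathcal W^2(\nu,\varphi)+\frac d2\int_0^\tau\Bigl(1-\int\nu_{\tau'}^{1+1/d}\Bigr)\dd\tau' .
\end{equation}

Now fix $r\ge0$ and let $\nu$ be the optimal marginal for $P_r\mu$. Since $\nu_\tau\le\kappa P_{r+\tau}\mu$, the left side of \eqref{eq:W} is at least $\cE_\kappa(P_{r+\tau}\mu)$. Hence $r\mapsto\cE_\kappa(P_r\mu)-\frac d2r$ is nonincreasing. By Fatou's lemma, its upper right derivative at $r>0$ is at most $-\frac d2\cD_\kappa(P_r\mu)$. The increment of a nonincreasing function is at most the integral of its derivative, and the lemma follows.
\end{proof}

\subsection{Conditional laws of the split process}

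\begin{proposition}\label{prop:split}
Let $X$ be as in Theorem~\ref{thm:occ}, and put $t_k=k/n$. Suppose that on each interval $(t_k,t_{k+1}]$ the coefficients are constant and $\F_{t_k}$-measurable. Then, on an extension of the probability space, there are a process $\widehat X$ and a $\mathbb G$-predictable field $p$ such that $p_t$ is the conditional density of $\widehat X_t$ given $\cG_t$, and
\begin{equation}\label{eq:split}
\sup_t\E|\widehat X_t-X_t|^2\le\frac Cn,\qquad
\sup_{\kappa\ge1}\E\int_0^1\bigl(\cE_\kappa(p_t)+\cD_\kappa(p_t)\bigr)\dd t\le C .
\end{equation}
The constant depends only on $d,\lambda,K$.
\end{proposition}

\begin{proof}
Adjoin to $\mathbb F$ an independent $d$-dimensional Brownian motion $W'$, leaving $\mathbb G$ unchanged. The matrix $\theta=\sqrt\lambda\,(\sigma\sigma^\top)^{-1}\sigma$ satisfies $\theta\theta^\top\le\Id$. Put
\[
\mathrm d\beta=\theta\dd W+(\Id-\theta\theta^\top)^{1/2}\dd W',\qquad
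\mathrm dM=\sigma\dd W+\rho\dd Y-\sqrt\lambda\dd\beta .
\]
Then $(\beta,Y)$ is a standard Brownian motion and $[M,\beta]=0$. Given $\F_{t_k}$, the increments of $(\beta,M,Y)$ on $[t_k,t_{k+1}]$ are jointly Gaussian. So those of $\beta$ are conditionally independent of those of $(M,Y)$.

Let $\mathcal H_k$ be generated by $\F_{t_k}$ and the increments of $\beta$ on this interval. Define
\[
\widehat X_t=X_{t_k}+\sqrt\lambda\,(\beta_t-\beta_{t_k})\quad(t_k<t\le t_{k+1}),\qquad
\Delta_k=X_{t_{k+1}}-\widehat X_{t_{k+1}} .
\]
The first bound in \eqref{eq:split} is immediate, and
\begin{equation}\label{eq:Delta}
|\E[\Delta_k\mid\mathcal H_k]|\le K/n,\qquad \E[|\Delta_k|^2\mid\mathcal H_k]\le C/n .
\end{equation}
Let $\mu_k$ be the conditional law of $X_{t_k}$ given $\cG_{t_k}$. The increments of $Y$ on $[t_k,t_{k+1}]$ are independent of $\mathcal H_k$. Hence $p_t:=P_{\lambda(t-t_k)}\mu_k$ is the conditional law of $\widehat X_t$ given $\cG_t$.

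Fix $\kappa$. Write the minimizer in \eqref{eq:E} for $p_{t_{k+1}}$ as $p_{t_{k+1}}(x)\dd x\,q(x,\mathrm dy)$. The kernel $q$ is $\cG_{t_k}\otimes\mathcal B(\R^d)$-measurable and has mass at most $\kappa$. The random measure
\[
\E\bigl[\delta_{X_{t_{k+1}}}\otimes q(\widehat X_{t_{k+1}},\cdot)\bigm|\cG_{t_{k+1}}\bigr]
\]
has second marginal $\varphi$ and first marginal at most $\kappa\mu_{k+1}$. It is therefore a competitor for $\mu_{k+1}$. The measure $q(\widehat X_{t_{k+1}},\cdot)$ is $\mathcal H_k$-measurable, and its expected mass is one for every $\kappa$. Thus \eqref{eq:Delta} gives
\begin{align*}
\E\cE_\kappa(\mu_{k+1})&\le\frac12\E\int|\widehat X_{t_{k+1}}-y+\Delta_k|^2\,q(\widehat X_{t_{k+1}},\mathrm dy)\\
&\le\Bigl(1+\frac1n\Bigr)\E\cE_\kappa(p_{t_{k+1}})+\frac Cn ,
\end{align*}
with $C$ independent of $\kappa$. Combining this with Lemma~\ref{lem:heat}, we get
\[
\E\cE_\kappa(\mu_{k+1})+\frac{\lambda d}2\,\E\int_{t_k}^{t_{k+1}}\cD_\kappa(p_t)\dd t\le\Bigl(1+\frac1n\Bigr)\E\cE_\kappa(\mu_k)+\frac Cn .
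\]
Moreover, $\cE_\kappa(\mu_0)\le(K^2+d)/2$, and $\cE_\kappa(p_t)\le\cE_\kappa(\mu_k)+C/n$ on $(t_k,t_{k+1}]$. The discrete Gronwall inequality and summation over $k$ prove \eqref{eq:split}.
\end{proof}

\subsection{Upper and lower bounds}

\begin{proof}[Proof of Theorem~\ref{thm:occ}]
First consider the process $\widehat X$ of Proposition~\ref{prop:split}. For $\mathbb G$-predictable $\psi\ge0$,
\[
\E\int_0^1\psi_t(\widehat X_t)\dd t=\E\int_0^1\!\!\int\psi p\dd x\dd t .
\]
Taking $\kappa=1$ in \eqref{eq:split} bounds $\E\iint p^{1+1/d}$. H\"older's inequality then gives (i) for $\widehat X$.

Next integrate Lemma~\ref{lem:level} with $\kappa=L^j$, $1\le j\le J$. By \eqref{eq:split},
\[
\mathbf m\bigl(p\le\tfrac12L^{-J}\varphi\bigr)\le2L\,\mathbf m\bigl(L^{-j}\varphi<p\le L^{1-j}\varphi\bigr)+\frac C{\log L}.
\]
The sets on the right are disjoint, so one of them has measure at most $1/J$. Choose $L$ and then $J$ so that $2L/J+C/\log L\le\delta/2$. For every $\mathbb G$-predictable $\psi$ with values in $[0,1]$, it follows that
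\begin{equation}\label{eq:lower}
\E\int_0^1\psi_t(\widehat X_t)\dd t\ge\tfrac12L^{-J}\Bigl(\int\psi\dd\mathbf m-\frac\delta2\Bigr).
\end{equation}

Now let $X$ be general. Its coefficients are limits in $\Q\otimes\mathrm dt$-measure of adapted step processes on dyadic grids, with values in the compact set described by \eqref{eq:ell}. We may let the mesh tend to zero. The corresponding processes $\widehat X$ converge to $X$ in $L^2(\Q\otimes\mathrm dt)$. So (i) and \eqref{eq:lower} hold for $X$ when $\psi$ is also bounded and continuous in $x$.

Such fields are dense in $L^1$ of the sum of $\mathbf m$ and the occupation measure of $X$, which is a finite measure on the predictable sets. The approximation can be chosen to preserve the range $[0,1]$, and to have support in a fixed ball if $\psi$ has bounded spatial support. This extends \eqref{eq:lower} to $\psi=\one_\Gamma$, which proves (ii). It also extends (i) to bounded fields with bounded support, and monotone convergence gives the general case.
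\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:filter}]
By Theorem~\ref{thm:occ}, the occupation measure of $X$ and $\Q\otimes\mathrm dt\otimes\mathrm dx$ have the same $\mathbb G$-predictable null sets. Disintegration in $(\omega,t)$ proves the claim for $\Q$. By Bayes' formula, the conditional laws under $\mathbb P$ and $\Q$ are equivalent.
\end{proof}

\section{The H\"older and gradient estimates}\label{sec:holder}

We isolate an approximate mean value property, show that it implies H\"older continuity, and verify it in our two settings.

The following rescaling will be used. Let $X$ be admissible on $[t,t+r^2]$, with $r\le1$ and $|X_t-x_0|\le r$. Let $E\in\F_t$ have positive probability. Then Theorem~\ref{thm:occ} applies under $\Q(\cdot\mid E)$ to
\begin{equation}\label{eq:scale}
s\longmapsto(X_{t+r^2s}-x_0)/r,
\end{equation}
with the filtration $(\F_{t+r^2s})_s$ and the rescaled Brownian increments. Under this change of variables, $\mathbb F^Y$-predictable fields become $\mathbb G$-predictable.

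\subsection{Decay of the spatial oscillation}

\begin{definition}
Let $f$ be a bounded, continuous, $\mathbb F^Y$-adapted field on $[0,T]\times B_2$. It satisfies condition $(\mathrm M)_N$ if the following holds whenever $x\in B_1$, $0<r\le1$ and $t+r^2\le T$. There are admissible processes $X^+$ and $X^-$ starting from $(t,x)$ such that
\[
\pm\bigl(f_t(x)-\E[f_\tau(X^\pm_\tau)\mid\F_t]\bigr)\le N\sqrt r
\]
for every stopping time $\tau\in[t,t+r^2]$ not exceeding the exit time of $X^\pm$ from $B_{3/2}$.
\end{definition}

\begin{proposition}\label{prop:osc}
There are $\alpha\in(0,1)$ and $C$, depending only on $d,\lambda,K$, such that $(\mathrm M)_N$ implies, almost surely,
\[
|f_t(x)-f_t(x')|\le C(\|f\|_\infty+N)\Bigl(\frac{|x-x'|}{\sqrt{1\wedge(T-t)}}\Bigr)^\alpha,\qquad t<T,\quad x,x'\in B_{1/2}.
\]
\end{proposition}

\begin{proof}
Every bounded $\mathbb F^Y$-martingale, viewed as a field constant in $x$, satisfies $(\mathrm M)_0$. So only the spatial oscillation can be expected to decay. Fix $t_0<T$ and $x_0\in B_{1/2}$, and put $r_0=\frac12\sqrt{1\wedge(T-t_0)}$. For $r\le r_0$ define
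\[
\varpi(r)=\esssup_\omega\ \sup_{t_0\le t\le t_0+r^2}\ \osc_{\overline B_r(x_0)}f_t .
\]
Let $c=c_{1/2}$ be the constant of Theorem~\ref{thm:occ}(ii). We claim that, for some $R=R(d,\lambda,K)\ge2$,
\begin{equation}\label{eq:decay}
\varpi(r)\le(1-c/4)\,\varpi(Rr)+2N\sqrt r\qquad\text{whenever }Rr\le r_0 .
\end{equation}

Take $t\in[t_0,t_0+r^2]$ and $x,x'\in\overline B_r(x_0)$. Let $X^+$ start from $(t,x)$ and $X^-$ from $(t,x')$. Let $\zeta$ be the first time either process leaves $B_{Rr}(x_0)$. By Doob's inequality, we can fix $R$ so that $\Q(\zeta\le t+r^2\mid\F_t)\le c/2$. Write $\varpi=\varpi(Rr)$, and define the $\mathbb F^Y$-predictable set
\[
\Gamma_s=\Bigl\{y\in\overline B_{Rr}(x_0):\ f_s(y)\le\min_{\overline B_{Rr}(x_0)}f_s+\varpi/2\Bigr\}.
\]
For $s\in[t,t+r^2]$, put $Z_s=f_{s\wedge\zeta}(X^+_{s\wedge\zeta})-f_{s\wedge\zeta}(X^-_{s\wedge\zeta})$. Both values are taken at the same time, so $Z_s\le\varpi$. If $s<\zeta$ and either $X_s^+\in\Gamma_s$ or $X_s^-\notin\Gamma_s$, then $Z_s\le\varpi/2$.

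Let $E\in\F_t$ have positive probability. After the rescaling \eqref{eq:scale}, either $\Gamma$ or its complement has $\mathbf m$-measure at least $1/2$. Apply Theorem~\ref{thm:occ}(ii) to $X^+$ in the first case and to $X^-$ in the second. Subtracting the exit probability, we find
\[
r^{-2}\int_t^{t+r^2}\Q(Z_s\le\varpi/2\mid E)\dd s\ge c/2 .
\]
Use $(\mathrm M)_N$ with $\tau=s\wedge\zeta$ and average in $s$. This gives
\[
\E[f_t(x)-f_t(x')\mid E]\le(1-c/4)\varpi+2N\sqrt r .
\]
Since $E$ is arbitrary, the bound holds almost surely. By continuity it holds simultaneously for all $t,x,x'$, which proves \eqref{eq:decay}.

Choose $\alpha\in(0,1/2)$ with $R^{-\alpha}>1-c/4$. Iteration yields $\varpi(r)\le C(\|f\|_\infty+N)(r/r_0)^\alpha$. Apply this to a countable dense set of $(t_0,x_0)$, and use the bound on $f$ when $|x-x'|>r_0$.
\end{proof}

\subsection{Linear equations with measurable coefficients}

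\begin{proof}[Proof of Theorem~\ref{thm:holder}]
By linearity, assume $\|f\|_\infty+\|\ell\|_*=1$. We verify $(\mathrm M)_C$, with $K+K^2$ in place of $K$.

Only $\sigma\sigma^\top$ enters the equation. So we may replace $\sigma$ by $(\sigma\sigma^\top)^{1/2}\ge\sqrt\lambda\,\Id$, acting on $d$ components of $W$. Outside $B_2$, extend $\sigma$ by $\sqrt\lambda\,\Id$ and the other coefficients by zero. A superscript $\eps<1/4$ denotes spatial mollification.

Fix $t,x,r$. Let $X$ solve \eqref{eq:X} from $(t,x)$ with the Lipschitz coefficients $(b-\rho h)^\eps$, $\sigma^\eps$, $\rho^\eps$. This process is admissible. Let $\zeta$ be the minimum of $t+r^2$ and its exit time from $B_{3/2}$. On $[t,\zeta]$, the It\^o--Wentzell formula \cite[Theorem~3.1]{Kr11} gives
\begin{equation}\label{eq:IW}
\mathrm df^\eps_s(X_s)=\bigl[(R_\eps-\ell)(X_s)-h(X_s)\cdot G_s\bigr]\dd s+G_s\cdot\mathrm dY_s+\widetilde G_s\cdot\mathrm dW_s .
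\end{equation}
Here $G=(g^\eps+\rho^{\eps\top}Df^\eps)(X)$ and $\widetilde G=(\sigma^\eps Df^\eps)(X)$. If $\Lambda$ denotes the expression in parentheses in \eqref{eq:BSPDE}, the remainder is
\begin{align*}
R_\eps={}&\tfrac12(\sigma^\eps\sigma^\eps+\rho^\eps\rho^{\eps\top})^{ij}D_{ij}f^\eps+(\rho^\eps)^{ik}D_i(g^\eps)^k\\
&+\bigl((b-\rho h)^\eps+\rho^\eps h\bigr)\cdot Df^\eps+h\cdot g^\eps+\ell-\Lambda^\eps .
\end{align*}

The space $L^{d+1}$ is dense in $\mathbb X$, by truncation on the set where $\|\psi_t\|_\infty$ is large. Mollification and multiplication by the mollified coefficients are uniformly bounded on $\mathbb X$ and converge strongly on $L^{d+1}$. Hence $R_\eps\to0$ in $\mathbb X(B_{7/4})$. Theorem~\ref{thm:occ}(i) gives $\E\int_t^\zeta|\psi|(X_s)\dd s\le C\|\psi\|_{\mathbb X}$, uniformly in $\eps$. Therefore
\[
e_\eps:=\E\Bigl[\int_t^\zeta|R_\eps|(X_s)\dd s+2\sup_{[0,T]\times\overline B_{3/2}}|f^\eps-f|\Bigm|\F_t\Bigr]\longrightarrow0\quad\text{in }L^1 .
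\]
The same theorem, applied through \eqref{eq:scale}, gives
\[
\E\Bigl[\int_t^\zeta|\ell|(X_s)\dd s\Bigm|\F_t\Bigr]\le Cr^{d/(d+1)}\le C\sqrt r .
\]

Work on the event $\{e_\eps\le\sqrt r\}$. It\^o's formula for $|f^\eps_s(X_s)|^2$, localization and Young's inequality yield $\E[\int_t^\zeta(|G|^2+|\widetilde G|^2)\dd s\mid\F_t]\le C$. Hence $\E[\int_t^\zeta|h\cdot G|\dd s\mid\F_t]\le Cr$. By \eqref{eq:IW}, on this event,
\[
\bigl|f_t(x)-\E[f_\tau(X_\tau)\mid\F_t]\bigr|\le C\sqrt r\qquad\text{for all stopping times }\tau\in[t,\zeta].
\]

Choose $\eps_j\to0$ with $e_{\eps_j}\to0$ almost surely. Use the process for $\eps_j$ on the $\F_t$-measurable event that $j$ is the first index with $e_{\eps_j}\le\sqrt r$. The resulting process is admissible and serves as both $X^+$ and $X^-$. Proposition~\ref{prop:osc} completes the proof.
\end{proof}

\subsection{The value function}

\begin{proof}[Proof of Theorem~\ref{thm:grad}]
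We use the following facts from \cite[Proposition~3.3 and Theorem~3.4]{Qiu18}. The field $V$ is bounded, continuous in $(t,x)$, and $C$-Lipschitz in $x$. It satisfies the dynamic programming principle between stopping times. In particular, for $X=X^{t,x,u}$ and every stopping time $\tau\in[t,T]$,
\begin{equation}\label{eq:DPP}
J(t,x;u)\le\E\Bigl[V_\tau(X_\tau)+\int_t^\tau\ell_s(X_s,u_s)\dd s\Bigm|\F_t\Bigr]\le V_t(x).
\end{equation}
Controls can be pasted along countable $\F_t$-measurable partitions. So for each $\eps>0$, some control is $\eps$-optimal almost surely.

The field $V$ is $\mathbb F^Y$-adapted. To see this, consider controls on $(t,T]$ that equal $u^j$ on $E_j$. Here $(E_j)$ is a finite partition measurable for $\sigma(W_s:s\le t)$, and each $u^j$ is predictable for $\F^Y_s\vee\sigma(W_{s'}-W_t:t\le s'\le s)$. These controls are dense for convergence in measure, under which $J$ is continuous. Each $J(t,x;u^j)$ is $\F^Y_t$-measurable by independence. Hence so is $V_t(x)$.

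As in the deterministic theory, we apply the H\"older estimate to difference quotients. For $z\ne0$ put $f_s(x)=(V_s(x+z)-V_s(x))/|z|$, so that $\|f\|_\infty\le C$. Fix $t,x,r$. For a control $u$, write $X=X^{t,x,u}$ and $X'=X^{t,x+z,u}$. The Lipschitz bounds on the coefficients give
\[
\E\Bigl[\sup_{t\le s\le t+r^2}|X'_s-X_s-z|^2\Bigm|\F_t\Bigr]\le C|z|^2r^2 .
\]
Let $u$ be $r|z|$-optimal from $(t,x+z)$. Use the first inequality of \eqref{eq:DPP} for $X'$ and the second for $X$. For $\tau\le t+r^2$,
\[
|z|f_t(x)\le\E[V_\tau(X'_\tau)-V_\tau(X_\tau)\mid\F_t]+Cr|z|\le|z|\,\E[f_\tau(X_\tau)\mid\F_t]+Cr|z| .
\]
So $X$ serves as $X^+$. A control that is $r|z|$-optimal from $(t,x)$ gives $X^-$ in the same way. Thus $f$ and all its translates satisfy $(\mathrm M)_C$, uniformly in $z$.

By Proposition~\ref{prop:osc} and continuity in $z$, almost surely all difference quotients of $V_t$ have $C^\alpha(\R^d)$ seminorm at most $C(T-t)^{-\alpha/2}$. The Arzel\`a--Ascoli theorem shows that the distributional gradient of $V_t$ is continuous and satisfies the asserted bound.
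\end{proof}

\section{Construction of the singular solution}\label{sec:example}

This section is deterministic, time runs forward, and the notation is local to it. The solution is built in stages. In suitable coordinates, each stage is a small convex perturbation of the heat equation. It starts near a quadratic polynomial plus a fixed harmonic polynomial $H$. The nonlinearity creates a small copy of $H$ in permuted variables, and an anisotropic dilation restores its size. Since $H$ is linear in $d-2$ variables, all of these can be contracted at the cost of a single factor in amplitude. This is the source of the exponent $d/(d-2)$.

Fix $d\ge5$ and $\alpha\in(2/(d-2),1)$. Choose an integer $m>d$ so large that
\begin{equation}\label{eq:m}
m+d<(1+\alpha)\,\frac{2+m(d-2)}d ,
\end{equation}
and put $q=2m$.

\subsection{The profile and its Taylor coefficients}

Identify $\mathbb C$ with $\R^2$ and write $\xi=x_1+ix_2$. Let $\omega_3,\dots,\omega_d$ be the first $d-2$ terms of the sequence $1,\,i,\,\xi,\,i\xi,\,\xi^2,\,i\xi^2,\dots$ Let $\Omega_j$ be the complex monomial with $\Omega_j''=\omega_j$. Its degree $n_j$ satisfies $2\le n_j<d$. Define
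\[
H(x)=\operatorname{Re}\sum_{j=3}^dx_j\Omega_j(\xi),\qquad
\zeta=\sum_{j=3}^dx_j\omega_j(\xi),\qquad
\Xi(x)=(\xi,\zeta)\in\R^4 .
\]
The polynomial $H$ is harmonic. For the linear map $\Pi M=(M_{13},-M_{23},M_{11},-M_{12})$, we have $\Pi D^2H=\Xi$.

Let $\cI$ be the set of multi-indices $\beta$ with $3\le|\beta|<q$ and $|\beta|-\beta_3-\beta_4\le1$. For a function $\psi$ on $(0,1)\times\R^4$, put
\[
\cT\psi=\int_0^1e^{(1-s)\Delta}\bigl[\psi(s,\Xi(\cdot))\bigr]\dd s .
\]

\begin{lemma}\label{lem:jets}
\textup{(i)} There are functions $\psi^\beta\in C_c^\infty((0,1)\times\R^4)$, $\beta\in\cI$, such that $D^{\beta'}\cT\psi^\beta(0)=\one_{\{\beta=\beta'\}}$ for all $\beta,\beta'\in\cI$.

\textup{(ii)} For $\psi^*(z)=\frac12|z|^2$, we have $D^\beta\cT\psi^*(0)=0$ for all $\beta\in\cI$, and $D^2\cT\psi^*(0)$ is positive definite.
\end{lemma}

\begin{proof}
(i) It suffices to show that the functionals $\psi\mapsto D^\beta\cT\psi(0)$ are linearly independent. A linear relation provides an operator
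\[
\mathcal P=P_0(D_3,D_4)+\sum_{j\ne3,4}P_j(D_3,D_4)D_j ,
\]
with polynomials $P_j$, such that $\mathcal Pe^{\tau\Delta}[\psi\circ\Xi](0)=0$ for all $\tau\in(0,1)$ and $\psi\in C_c^\infty(\R^4)$. Placing the derivatives on the heat kernel extends this identity to bounded continuous $\psi$.

Take $\psi=\chi(\xi)e^{ik\cdot\zeta}$, where $\chi\in C_c^\infty(\R^2)$, $k\in\R^2\setminus\{0\}$, and the dot is the real scalar product. If $\mathsf h_\tau$ is the planar heat kernel, then
\[
e^{\tau\Delta}[\psi\circ\Xi](x)=\int_{\R^2}\mathsf h_\tau(\xi-y)\chi(y)\exp\sum_{j\ge3}\bigl(ix_j\,k\cdot\omega_j(y)-\tau(k\cdot\omega_j(y))^2\bigr)\dd y .
\]
Since $\chi$ is arbitrary, for all $y$ and $\tau$ we obtain
\[
P_0(ik)+\frac{y_1P_1(ik)+y_2P_2(ik)}{2\tau}+i\sum_{j\ge5}P_j(ik)\,k\cdot\omega_j(y)=0 .
\]
Varying $\tau$ gives $P_1(ik)=P_2(ik)=0$. For $j\ge5$, the functions $k\cdot\omega_j$ are distinct members of the family $\operatorname{Re}(\bar ky^l)$, $-\operatorname{Im}(\bar ky^l)$, $l\ge1$. Together with the constant $1$, they are linearly independent. So every $P_j(ik)$ vanishes for every $k\neq0$, and $\mathcal P=0$.

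(ii) The second derivatives of $\psi^*\circ\Xi$ in $(x_3,x_4)$ are constant. Each $\beta\in\cI$ has $\beta_3+\beta_4\ge2$ and $|\beta|\ge3$, so $D^\beta(\psi^*\circ\Xi)=0$. If $Z$ has density $\mathsf h_\tau$, then
\[
2e^{\tau\Delta}[\psi^*\circ\Xi](x)=\E|\xi+Z|^2+2\tau\sum_j\E|\omega_j(\xi+Z)|^2+\E\Bigl|\sum_jx_j\omega_j(\xi+Z)\Bigr|^2 .
\]
The first two terms form a strongly convex function of $\xi$. At the origin, the Hessian of the third involves only $x_3,\dots,x_d$. It is positive definite in these variables because the $\omega_j$ are linearly independent over $\R$.
\end{proof}

For $R\ge1$, $\theta\in\R^\cI$ and $(z_0,z)\in\R\times\R^4$, define
\[
G_\theta(t,z_0,z)=R\sqrt{R^2z_0^2+|z|^2}-R^2z_0+z_0\sum_{\beta\in\cI}\theta_\beta\psi^\beta(t,z/z_0),
\]
where the last term is taken to be zero for $z_0\le0$. This function is positively homogeneous of degree one in $(z_0,z)$ and smooth away from the origin. Write $\psi_\theta=G_\theta(\cdot,1,\cdot)$.

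As $R\to\infty$, $\psi_0$ and its derivatives converge pointwise to those of $\psi^*$, with polynomial bounds uniform in $R$. Also $D_z^2\psi_0\ge\frac13\Id$ on $\{|z|\le R\}$. By Lemma~\ref{lem:jets}, we can fix first a small $c_0>0$ and then a large $R$ so that the following holds for $|\theta|\le c_0$. The function $\psi_\theta(t,\cdot)$ is convex, and
\begin{equation}\label{eq:jet0}
\bigl|(D^\beta\cT\psi_\theta(0))_{\beta\in\cI}-\theta\bigr|\le c_0/4,\qquad D^2\cT\psi_\theta(0)\ge2c_0\,\Id .
\end{equation}
Then $G_\theta(t,\cdot)$ is convex on $\R^5$. Indeed, on $\{z_0>0\}$ it is the perspective of a convex function. Near every other nonzero point it coincides with the convex function $G_0$.

\subsection{The renormalization step}

For a symmetric matrix $N\ge0$ with $\tr N\ge1$, define
\[
L_NM=\Bigl(\frac{\tr M}{\tr N},\ \Pi\Bigl(M-\frac{\tr M}{\tr N}N\Bigr)\Bigr),\qquad
F_{N,\theta}(t,M)=\tr M+\delta\,G_\theta(t,L_NM).
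\]
Since $|N|\le\tr N$, the linear maps $L_N$ are uniformly bounded. Since $H$ is harmonic,
\begin{equation}\label{eq:LN}
L_N(N+D^2H)=(1,\Xi).
\end{equation}
The operator $F_{N,\theta}(t,\cdot)$ is convex and positively homogeneous. For small $\delta>0$, it is the support function of a compact convex subset of $\{\frac12\Id\le A\le\frac32\Id\}$.

We use two standard facts. First, the equation $\partial_tw=F_{N,\theta}(t,D^2w)$ with bounded Lipschitz initial data has a unique bounded viscosity solution. This solution is Lipschitz in $x$, stable under perturbation of $\theta$, and equal to the value function of the corresponding control problem \cite{FS}.

The second is the Evans--Krylov theorem with regular dependence on time \cite{Kr82,Wang}. Suppose that $\mathcal H(t,x,M)$ is convex and uniformly elliptic in $M$, and Lipschitz in $(t,x)$ with constant $C(1+|M|)$. Then viscosity solutions of $\partial_t\phi=\mathcal H(t,x,D^2\phi)$ satisfy interior parabolic $C^{2,\alpha_0}$ estimates for some $\alpha_0>0$. The bounds depend only on these structural constants, $\sup|\phi|$ and $\sup|\mathcal H(\cdot,\cdot,0)|$.

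Call a bounded Lipschitz function $w_0$ \emph{prepared, with matrix $N$}, if $N\ge0$, $\tr N\ge1$, and
\begin{equation}\label{eq:prepared}
\bigl|w_0(x)-\mathsf a(x)-\tfrac12Nx\cdot x-H(x)\bigr|\le\delta^2\br x^q\qquad(x\in\R^d)
\end{equation}
for some affine function $\mathsf a$. For $0<\eta\le1/2$, define a linear map $S$, with indices taken modulo $d$, by
\[
(Sx)_{j+2}=\eta\,x_j\quad(j=1,2),\qquad (Sx)_{j+2}=\eta^mx_j\quad(j=3,\dots,d).
\]

\begin{proposition}\label{prop:step}
There are $\delta,c_1,c_2>0$ such that the following holds for all sufficiently small $\eta$, with $\mathcal A=c_1\delta\eta^{m+d}$. Let $w_0$ be prepared with matrix $N$. Then there is $|\theta|\le c_0$ for which the solution of
\[
\partial_tw=F_{N,\theta}(t,D^2w),\qquad w(0)=w_0,
\]
has the following property: $x\mapsto\mathcal A^{-1}w(1,Sx)$ is prepared, with a matrix $N'$ such that $N'_{11}\ge c_2\eta^{2-m-d}$.
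\end{proposition}

\begin{proof}
Constants $C$ in this proof are independent of $w_0,N,\theta,\delta,\eta$.

\emph{Comparison with the linear problem.}
Write $w=\mathsf a+\frac12Nx\cdot x+t\tr N+H+\delta\phi$. By \eqref{eq:LN} and \eqref{eq:prepared},
\begin{equation}\label{eq:phi}
\partial_t\phi=\Delta\phi+G_\theta\bigl(t,(1,\Xi)+\delta L_ND^2\phi\bigr),\qquad |\phi(0,x)|\le\delta\br x^q .
\end{equation}
Let $\bar\phi$ solve $\partial_t\bar\phi=\Delta\bar\phi+\psi_\theta(t,\Xi)$ with $\bar\phi(0)=0$, so that $\bar\phi(1)=\cT\psi_\theta$. We have $|D^2\bar\phi|\le C\br x^q$. Since $G_\theta$ is Lipschitz, $\bar\phi$ satisfies the equation in \eqref{eq:phi} up to an error of at most $C\delta\br x^q$.

For a suitable $C$, the functions $\bar\phi\pm\delta e^{Ct}\br x^q$ are therefore a strict supersolution and a strict subsolution. Both $\phi$ and $\bar\phi$ are $O(|x|^d)$ at infinity, and $d<q$. The maximum principle gives
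\begin{equation}\label{eq:close}
|\phi-\bar\phi|\le C\delta\br x^q,\qquad |\phi|\le C\br x^q\qquad\text{on }[0,1]\times\R^d .
\end{equation}

The Evans--Krylov estimate, applied to \eqref{eq:phi}, bounds the $C^{2,\alpha_0}$ norm of $\phi$ on $[\frac12,1]\times B_2$ by $C$. For small $\delta$, the argument $z_0$ of $G_\theta$ is then at least $1/2$ on this set. In that range $G_\theta$ is smooth. The linear Schauder estimates, applied to successive difference quotients, give
\begin{equation}\label{eq:Cq}
\|\phi(1)\|_{C^q(B_1)}\le C .
\end{equation}
By interpolation with \eqref{eq:close}, $\phi(1)-\cT\psi_\theta\to0$ in $C^{q-1}(B_1)$ as $\delta\to0$, uniformly in all the data. In view of \eqref{eq:jet0}, we can now fix $\delta$ so that
\begin{equation}\label{eq:jet1}
|\mathsf j(\theta)-\theta|\le c_0/2,\qquad D^2\phi(1,0)\ge c_0\,\Id,
\end{equation}
where $\mathsf j(\theta)=(D^\beta\phi(1,0))_{\beta\in\cI}$.

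\emph{Choice of $\theta$.}
Consider the polynomial
\[
P(y)=c_1\eta^{m+d}H(S^{-1}y)=c_1\sum_{j=3}^d\eta^{d-n_j}\,y_{j+2}\operatorname{Re}\Omega_j(y_3+iy_4).
\]
All its monomials have indices in $\cI$. Fix $c_1$ so small that $\mathsf p=(D^\beta P(0))_{\beta\in\cI}$ satisfies $|\mathsf p|\le c_0/2$ for every $\eta$. The map $\mathsf j$ is continuous, by stability and \eqref{eq:Cq}. By \eqref{eq:jet1}, the map $\theta\mapsto\mathsf p+\theta-\mathsf j(\theta)$ sends the ball $\{|\theta|\le c_0\}$ into itself. Brouwer's theorem provides $\theta$ with $\mathsf j(\theta)=\mathsf p$.

\emph{Rescaling.}
By \eqref{eq:close}, \eqref{eq:Cq} and Taylor's formula, for all $y\in\R^d$,
\[
w(1,y)=\mathsf a'(y)+\tfrac12\bigl(N+\delta D^2\phi(1,0)\bigr)y\cdot y+\delta P(y)+Q(y)+\mathsf r(y),\qquad|\mathsf r(y)|\le C|y|^q .
\]
Here $\mathsf a'$ is affine. The polynomial $Q$ is the sum of $H$ and the Taylor terms of $\delta\phi(1)$ with $3\le|\beta|<q$ and $\beta\notin\cI$. Its coefficients are bounded by $C$. Each of its monomials has degree at least two in the variables other than $y_3,y_4$. Under $y=Sx$, each of those variables carries a factor $\eta^m$. Since also $|Sx|\le\eta|x|$ and $q=2m$,
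\[
\mathcal A^{-1}\bigl(|Q(Sx)|+|\mathsf r(Sx)|\bigr)\le\frac{C\eta^{m-d}}{c_1\delta}\br x^q\le\delta^2\br x^q
\]
for small $\eta$. By construction, $\mathcal A^{-1}\delta P(Sx)=H(x)$. Finally,
\[
N'=\mathcal A^{-1}S^\top\bigl(N+\delta D^2\phi(1,0)\bigr)S\ge0 .
\]
As $Se_1=\eta e_3$, \eqref{eq:jet1} gives $N'_{11}\ge(c_0/c_1)\eta^{2-m-d}$. This is at least one for small $\eta$.
\end{proof}

\subsection{Iteration and blow-up}

\begin{proof}[Proof of Theorem~\ref{thm:example}]
Let $\chi\in C_c^\infty(\R^d)$ equal one on $B_1$. For large $R'$, the function $\gamma(x)=\chi(x/R')(\frac12|x|^2+H(x))$ is prepared with matrix $N_0=\Id$. Proposition~\ref{prop:step} yields operators $F_n=F_{N_n,\theta_n}$ and solutions $w_n$ with
\[
w_0(0,\cdot)=\gamma,\qquad w_{n+1}(0,x)=\mathcal A^{-1}w_n(1,Sx).
\]

\emph{The equation.}
Under $d$ successive shifts by two, each index returns to its place and lies in $\{1,2\}$ exactly twice. This holds for both parities of $d$. Hence
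\[
S^d=\varrho^d\,\Id,\qquad\text{where }\varrho=\eta^{(2+m(d-2))/d}.
\]
The matrices $O_n=(S/\varrho)^n$ thus take finitely many values, all invertible. Put $t_n=\sum_{k<n}\varrho^{2k}$ and $T=\lim t_n$. Define $u$ on $[0,T)\times\R^d$ by
\[
u(t_n+\varrho^{2n}s,S^nx)=\mathcal A^nw_n(s,x),\qquad 0\le s\le1 .
\]
The pieces agree at the times $t_n$. By homogeneity, $\partial_tu=F(t,D^2u)$ on each interval $(t_n,t_{n+1})$, where
\[
F(t_n+\varrho^{2n}s,M)=F_n(s,O_n^\top MO_n).
\]
So $F(t,M)=\max_{A\in\mathsf A_t}\tr(AM)$. The sets $\mathsf A_t$ are compact, convex and piecewise continuous in $t$. They lie in a fixed set $U=\{A=A^\top:\Lambda^{-1}\Id\le A\le\Lambda\,\Id\}$.

For $v\in U$, let $\sigma_t(v)$ be the positive square root of twice the projection of $v$ onto $\mathsf A_{T-t}$. At $t=0$ put $\sigma_0(v)=\Id$. Take $W$ of dimension $d$ and $b=\rho=\ell=0$. Assumption~\ref{ass:control} then holds. The control representation on each interval and dynamic programming give $V_t=u(T-t)$ for $t>0$. By continuity of $V$, $V_0=\lim_{t\uparrow T}u(t)$.

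\emph{Second differences at the final time.}
Fix $n\ge1$ and put $\tilde u(t,x)=\mathcal A^{-n}u(t,S^nx)$ for $t\ge t_n$. This function solves $\partial_t\tilde u=\widetilde F(t,D^2\tilde u)$, where on the interval with index $n+k$,
\[
\widetilde F(t,M)=\varrho^{-2(n+k)}F_{n+k}\bigl(s,(S^k)^\top MS^k\bigr),\qquad t=t_{n+k}+\varrho^{2(n+k)}s .
\]
The Lipschitz constant $\mathsf l(t)$ of $\widetilde F(t,\cdot)$ satisfies $\int_{t_n}^T\mathsf l\le C\sum_k\eta^{2k}\le C$. Here and below $C$ is independent of $n$ and $\eta$. By \eqref{eq:prepared} and the maximum principle, $\tilde u$ lies between the barriers
\[
\mathsf a(x)+\tfrac12N_nx\cdot x+\int_{t_n}^t\widetilde F(t',N_n)\dd t'\ \pm\ C\exp\Bigl(C\int_{t_n}^t\mathsf l\Bigr)\br x^q .
\]
Take the second difference at the origin with step $e_1$, and let $t\uparrow T$. With $y_n=S^ne_1$,
\[
V_0(y_n)+V_0(-y_n)-2V_0(0)\ge\mathcal A^n\bigl((N_n)_{11}-C\bigr)\ge\mathcal A^n,
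\]
provided $\eta$ is small. By \eqref{eq:m}, we may also take $\eta$ so small that $\mathcal A>\varrho^{1+\alpha}$.

When $n$ is a multiple of $d$, we have $|y_n|=\varrho^n$. Along these $n$, the second difference divided by $|y_n|^{1+\alpha}$ tends to infinity. Hence $V_0$ is not $C^{1,\alpha}$ near the origin.
\end{proof}

\section{Concluding remarks}\label{sec:end}

For super-parabolic BSPDEs, measurability of the coefficients suffices for a spatial H\"older estimate. For the stochastic HJB equation, Lipschitz data give a H\"older continuous gradient. Convexity of the Hamiltonian does not give bounded second derivatives, even for data that are smooth in space. The obstruction is the lack of time regularity, which a general predictable coefficient allows.

Several questions remain. Theorem~\ref{thm:holder} is an a priori estimate on $f$. It does not assert solvability for measurable coefficients, and it gives no estimate on $g$. Our constant $c_\delta$ is far smaller than a power of $\delta$, so we have not proved a weak Harnack inequality in $L^\eps$ form. Finally, Theorem~\ref{thm:example} leaves open whether the Evans--Krylov estimate holds for bounded time-measurable Bellman coefficients in dimensions two, three and four.

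\end{document}
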